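# On dispersive shocks in Hamiltonian perturbations of scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hamiltonian perturbation $u_t+f(u)_x+\epsilon^2u_{xxx}=0$ of a conservation law after the gradient catastrophe, without assuming integrability. According to Gurevich and Pitaevskii, a shock should be replaced by an expanding zone of oscillations, described by a self-similar solution of the Whitham equations. We prove that every such dispersive shock, of any strength, is the zero dispersion limit of exact solutions whose initial data converge strongly to a step. The asymptotics holds for all positive times and across the whole zone. We also show that every sufficiently weak shock of a genuinely nonlinear conservation law has a dispersive counterpart. The main tool is a positivity property of the energy flux across the characteristics of one family of the Whitham equations.

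**Contents.** 1. Introduction. 2. Basic facts about periodic waves and their modulations. 3. The flux estimate. 4. Proof of the Realization Theorem. 5. Weak dispersive shocks. 6. Examples and concluding remarks. Appendix: The Cauchy problem on a bounded background.

## 1 Introduction

Let $f=F'$ be a smooth function on $\mathbb R$. The generalized Korteweg–de Vries equation
$$u_t+f(u)_x+\epsilon^2u_{xxx}=0\tag{1.1}$$
is a Hamiltonian perturbation of the conservation law $v_t+f(v)_x=0$. Its Hamiltonian is $\int(F(u)-\frac12\epsilon^2u_x^2)\,dx$ and its Poisson bracket is $\delta'(x-y)$. Inverse scattering is available when $f$ is a polynomial of degree at most three.

A general theory of Hamiltonian perturbations was proposed by Dubrovin, Liu and Zhang [10]. They proved that, in the semisimple bihamiltonian case, a formal reducing transformation maps solutions of the hyperbolic system to solutions of the perturbed one. For scalar equations such a transformation exists without integrability [18]. Before breaking, the perturbative expansion for (1.1) was justified in [21]. The expansion becomes singular at the gradient catastrophe, near which a universal behavior was conjectured in [9] and proved for KdV in [7].

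We are concerned with the next stage, when the conservation law has a shock of a size independent of $\epsilon$. Gurevich and Pitaevskii [14] proposed to replace the shock by a modulated periodic wave governed by Whitham's equations [22]. The amplitude of this wave vanishes at one edge of the oscillation zone, and its wave number vanishes at the other. For KdV the picture was established in [16, 8, 12].

The proposal makes no reference to integrability, and it is widely used for non-integrable equations [13]. To our knowledge it has not been proved for any of them; see the discussion in [2]. The closest rigorous results concern the Whitham equations near the two edges [2], modulations of plane waves of Schrödinger equations [11, 4], and the stability of a single periodic wave [1, 5].

We now give the definitions. Let $\mathcal P$ be the space of real polynomials of degree at most two. A *wave* is a polynomial
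$$Y(u)=h+mu+\tfrac12cu^2$$
together with an interval $[u_-,u_+]$ such that $Y-F$ is positive inside it and has simple zeros at its ends. A wave determines a periodic solution of
$$\tfrac12U_s^2=Y(U)-F(U),\qquad U_{ss}=m+cU-f(U),\tag{1.2}$$
which gives a solution of (1.1) when $s=(x-ct)/\epsilon$.

Denote the period by $1/k$ and the mean value by $\langle\cdot\rangle$. We write the profile as a $1$-periodic function $U(\varphi;Y)$ of $\varphi=ks$, with its maximum at $\varphi=0$. The *Whitham equations* are
$$k_t+(ck)_x=0,\quad \langle U\rangle_t+(c\langle U\rangle+m)_x=0,\quad \langle\tfrac12U^2\rangle_t+(c\langle\tfrac12U^2\rangle-h)_x=0.\tag{1.3}$$
The last two are the averages of the conservation laws of (1.1) with densities $u$ and $u^2/2$. Introduce the action and a constant bilinear form on $\mathcal P$:
$$W(Y)=\oint U_s^2\,ds,\qquad S(p,r)=pr''-p'r'+p''r .$$
The following form of (1.3) is classical, see [22, 2, 3].

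**Lemma 1.1.** *The equations (1.3) are equivalent to*
$$kW''(p,Y_t+cY_x)=S(p,Y_x)\quad\text{for all }p\in\mathcal P.$$
*If $W''(y,\cdot)=\mu S(y,\cdot)$ with $\mu\neq0$, then $y$ is a characteristic vector with the speed $\lambda=c-1/(k\mu)$.*

**Definition 1.2.** A wave is *regular* if $S^{-1}W''$ has three distinct nonzero real eigenvalues, that is, if (1.3) is a strictly hyperbolic evolutionary system at this wave.

The form $S$ has the signature $(+,-,-)$, and the three characteristic vectors of a regular wave are $S$-orthogonal. So exactly one of them satisfies $S(y,y)>0$. We call it *principal* and normalize it by $y''=2$. Since $-S(y,y)$ is the discriminant of $y$, this polynomial is positive on $\mathbb R$. From now on $y,\mu,\lambda$ refer to the principal family. For KdV it is the family used in [14].

**Definition 1.3.** A *dispersive shock* from $u_l$ to $u_r$ is a smooth curve of regular waves $Y(\xi)$, defined on a bounded interval $\xi_-<\xi<\xi_+$, with the following properties.

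1. It is a centered rarefaction wave of the principal family: $dY/d\xi$ is proportional to $y$, and $\lambda(Y(\xi))=\xi$.
2. As $\xi\to\xi_-$, the polynomials $Y(\xi)$ converge and $[u_-,u_+]$ shrinks to $u_l$, a nondegenerate maximum of the limiting function $Y-F$.
3. As $\xi\to\xi_+$, the polynomials and the intervals converge to those of a solitary wave with the value $u_r$ at infinity.

Given a dispersive shock and a phase $\Theta(x,t)$, define for $t\ge0$
$$u^\epsilon_\Theta(x,t)=\begin{cases}u_l,&x\le\xi_-t,\\ U\big(\Theta(x,t)/\epsilon;\,Y(x/t)\big),&\xi_-t<x<\xi_+t,\\ u_r,&x\ge\xi_+t.\end{cases}$$
At $t=0$ this is the step from $u_l$ to $u_r$. Our main result is the following.

**Realization Theorem.** *For any dispersive shock there are phases $\Theta=\Theta^\epsilon$ such that*
$$(\Theta_x,\Theta_t)\to(k,-ck)\big(Y(x/t)\big)\qquad(\epsilon\to0)$$
*locally uniformly in the sector $\xi_-t<x<\xi_+t$, and the following statements hold.*

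*i) Assume that $f'$ is bounded. Then there are smooth initial data, equal to $u_l$ and $u_r$ on the two sides of a bounded interval, whose global solutions $u^\epsilon$ of (1.1) satisfy*
$$\lim_{\epsilon\to0}\ \sup_{0\le t\le T}\|u^\epsilon(\cdot,t)-u^\epsilon_\Theta(\cdot,t)\|_{L^2(\mathbb R)}=0\quad\text{for every }T>0.\tag{1.4}$$
*In particular, the initial data converge to the step in $L^2(\mathbb R)$.*

*ii) For an arbitrary smooth $f$ there are uniformly bounded classical solutions $u^\epsilon$ in domains $\{x\ge-L_\epsilon,\ 0\le t\le L_\epsilon\}$, with $L_\epsilon\to\infty$, that satisfy (1.4) with $\mathbb R$ replaced by any bounded interval.*

We assume neither smallness, nor analyticity, nor stability of the periodic waves. The bound on $f'$ is used only far from the oscillation zone. The shock itself depends only on the restriction of $f$ to a compact interval.

The next result shows that the theorem applies to all weak shocks.

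**Theorem 1.4.** *Let $f''(u_*)\ne0$. If $u_l$ and $u_r$ are sufficiently close to $u_*$ and $f'(u_l)>f'(u_r)$, then there is a dispersive shock from $u_l$ to $u_r$.*

The Realization Theorem determines the weak limits.

**Corollary 1.5.** *Let $g$ be a bounded continuous function, or $g(u)=u$. For $t>0$ the functions $g(u^\epsilon)$ converge as distributions to $\langle g(U)\rangle(Y(x/t))$ in the sector, and to $g(u_l)$, $g(u_r)$ on its two sides.*

The same solutions can be followed through a gradient catastrophe.

**Corollary 1.6.** *In part i) assume also that $f''>0$ and $u_l>u_r$. Let $v(x,t)$, $t<0$, be the continuous centered compression wave of the conservation law that focuses into the step at $t=0$. Then $u^\epsilon(\cdot,t)-v(\cdot,t)\to0$ in $L^2(\mathbb R)$ for every $t<0$.*

These are existence results, and the initial data are chosen by the construction. Lax and Levermore [16] likewise replace the data by a special family converging in $L^2$. We do not prove that every family converging to the step has the same limit, and we obtain no rate of convergence.

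The difficulty is that errors in (1.1) may grow like $e^{Ct/\epsilon}$. The second variation of the energy at a periodic wave is indefinite, and there are no higher integrals to compensate for this. We use the *flux* of this energy instead. Modulo total derivatives, its flux across the principal characteristics is a square multiplied by a weight $n$. The weight solves a second order ODE which prevents it from acquiring a zero. So its positivity propagates from the small amplitude edge through the whole shock. This gives a right inverse of the linearized operator whose norm is polynomial in $1/\epsilon$.

The argument is related in spirit to the virial estimates for solitons of Martel and Merle [20]. We also use Kato's local smoothing and exponential weights [15], the two-scale expansion of Luke [19], and the standard passage from a Carleman estimate to solvability.

Section 2 contains the proof of Lemma 1.1, the construction of the weight, and the formal solutions. The linear estimate is proved in Section 3, the Realization Theorem and its corollaries in Section 4, and Theorem 1.4 in Section 5. The last section gives examples and open problems. Two standard facts about the Cauchy problem are collected in the Appendix.

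## 2 Basic facts about periodic waves and their modulations

Put $q(u)=\sqrt{2(Y-F)}$ on $[u_-,u_+]$. For a smooth function $g$ define
$$\Lambda(g)=\frac{\partial}{\partial h}\oint g(U)\,ds=-2\ \mathrm{f.p.}\!\int_{u_-}^{u_+}g\,q^{-3}\,du ,$$
where f.p. is the Hadamard finite part.

*Proof of Lemma 1.1.* From $W=2\int q\,du$ we obtain
$$dW(p)=\oint p(U)\,ds,\qquad W''(p,r)=\Lambda(pr).$$
The last two equations (1.3) say that $\langle p(U)\rangle_t+(c\langle p(U)\rangle-S(p,Y))_x=0$ for $p=u$ and $p=u^2/2$. Substituting $\langle p(U)\rangle=k\,dW(p)$ and using the first equation gives the assertion for these $p$. For $p=1$ the assertion is the first equation itself. The formula for $\lambda$ follows on putting $Y_x=y$, $Y_t=-\lambda y$. ∎

**Lemma 2.1.** *For a regular wave the equation*
$$yN''+3(y'N)'=-y\,q^{-3},\tag{2.1}$$
*understood in the sense of distributions and finite parts, has a unique solution supported in $[u_-,u_+]$. It has the form $N=nq$, where $n$ is smooth on $[u_-,u_+]$ and depends smoothly on the wave. Moreover,*
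$$n(u_\pm)=\frac1{(Y'-f)^2(u_\pm)},\qquad \mu=\oint n(U)U_s^2\,ds,\qquad \Lambda(1)=6\int N\,\frac{y'^2}{y^2}\,du.\tag{2.2}$$

*Proof.* The adjoint of the operator in (2.1) is $p\mapsto yp''-y'p'+y''p$. Its kernel is the plane $\{p\in\mathcal P:S(y,p)=0\}$. On this plane $\Lambda(yp)=\mu S(y,p)=0$. Hence a compactly supported solution exists, and it is clearly unique.

Near $u_-$ it equals
$$N(u)=-\,\mathrm{f.p.}\!\int_{u_-}^uG(u,v)\,q(v)^{-3}dv,\tag{2.3}$$
where the Cauchy kernel $G$ is smooth and vanishes for $u=v$. The substitution $v=u_-+\tau(u-u_-)$ shows that $N$ is $(u-u_-)^{1/2}$ times a smooth function of $u$ and of the parameters. The same holds at $u_+$.

Comparison of the leading singularities in (2.1) gives $n(u_\pm)$. Pairing (2.1) with $y$ gives $2S(y,y)\int N\,du=\Lambda(y^2)$, which is the second formula. Pairing it with $1/y$ gives the third. ∎

We call a regular wave *positive* if $n>0$ on $[u_-,u_+]$. By (2.2), a positive wave satisfies
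$$\mu>0,\qquad\Lambda(y^2)>0,\qquad\Lambda(1)>0.\tag{2.4}$$

**Lemma 2.2.** *All waves of a dispersive shock are positive.*

*Proof.* Positivity is an open condition on $\xi$. Let us show that it is also closed. A limit of positive waves has $n\ge0$, and $n(u_\pm)>0$ by (2.2). At an interior zero of $n$ we would have $N=N'=0$ and $N''\ge0$. This contradicts (2.1).

It remains to find one positive wave. Let $\xi\to\xi_-$, and map $[u_-,u_+]$ affinely onto $-1\le z\le1$. This only multiplies $S$ by a positive constant. After a normalization, $q^2\to1-z^2$ with all derivatives. Thus, up to a positive factor, $\Lambda$ tends to
$$\Lambda_0(g)=\frac1\pi\int_{-1}^1g''\sqrt{1-z^2}\,dz .$$
Its values on $1,z,z^2,z^3,z^4$ are $0,0,1,0,\frac32$. For $p=p_0+p_1z+\frac12p_2z^2$ the limiting eigenvalue problem is
$$\tfrac12p_2=\mu p_2,\qquad p_1=-\mu p_1,\qquad \tfrac12p_0+\tfrac38p_2=\mu p_0 .$$
Its only eigenvectors are the multiples of $1$ and of $z$, and $S(z,z)<0$.

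So the principal vector, rescaled to unit norm, tends to a positive constant. Equation (2.1) tends to $N''=-(1-z^2)^{-3/2}$, with the solution $N=\sqrt{1-z^2}$. By (2.3) the rescaled $n$ tends to $1$ uniformly. ∎

In the rest of this section, in Section 3, and in the first two statements of Section 4 we work in the following setting.

**(S)** $I$ is a bounded open interval containing $0$, and $Y(x,t)$ is a smooth solution of (1.3) on $\mathbb R\times\bar I$. It consists of positive waves and is constant for $x\ll0$ and for $x\gg0$.

We write $\partial=\epsilon\partial_x$. Given a phase $\Theta$, a *coefficient* is a function $A(\Theta/\epsilon,x,t;\epsilon)$, where $A(\varphi,x,t;\epsilon)$ is $1$-periodic in $\varphi$ and is bounded, uniformly in $\epsilon$, with all its derivatives in $\varphi,x,t$.

**Lemma 2.3.** *For every $\nu\ge1$ there are a phase $\Theta$ and a function $\bar u$ with the following properties.*

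- *$\Theta_x=k(Y)+O(\epsilon)$ and $\Theta_t=-ck(Y)+O(\epsilon)$, with all derivatives.*
- *$\bar u-U(\Theta/\epsilon;Y)$ is $\epsilon$ times a coefficient.*
- *The residual $\mathcal R=\epsilon\bar u_t+\partial f(\bar u)+\partial^3\bar u$ is $\epsilon^\nu$ times a coefficient, and it vanishes for $x\gg0$.*

*Proof.* We first regard $Y$ as an unknown and construct formal series
$$\mathcal U=U(\varphi;Y)+\sum_{j\ge1}\epsilon^jV_j,\qquad Y_t=\sum_{j\ge0}\epsilon^jB_j.\tag{2.5}$$
Here $V_j$ and $B_j$ are polynomials in $Y_x,Y_{xx},\dots$ of differential degrees $j$ and $j+1$. Their coefficients are smooth in $Y$, and those of $V_j$ also depend periodically on $\varphi$. We require $k_t+(ck)_x=0$ and
$$(\epsilon\partial_t-ck\partial_\varphi)\,\mathcal U+(\epsilon\partial_x+k\partial_\varphi)f(\mathcal U)+(\epsilon\partial_x+k\partial_\varphi)^3\mathcal U=0 .$$
At the order $\epsilon^{j+1}$ this equation reads
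$$k\partial_\varphi L_0V_{j+1}+\partial_YU\cdot B_j=\text{known terms},\qquad L_0=k^2\partial_\varphi^2+f'(U)-c.$$

By (2.4) the derivative of the period in $h$ is nonzero. So the periodic kernel of $L_0$ is spanned by $U_\varphi$, and the cokernel of $\partial_\varphi L_0$ is spanned by $1$ and $U$. The two solvability conditions prescribe $d\langle U\rangle(B_j)$ and $d\langle U^2\rangle(B_j)$. The equation for $k$ prescribes $dk(B_j)$. These three differentials are independent because $W''$ is nondegenerate. This determines $B_j$, and we choose $V_{j+1}$ orthogonal to the kernel of $\partial_\varphi L_0$. For $j=0$ the conditions are the averaged conservation laws, so $Y_t=B_0$ is the system (1.3).

Now solve the second equation (2.5) by a series $Y+\epsilon Y_1+\cdots$, starting from the given solution, with $Y_j(x,0)=0$. Each $Y_j$ satisfies a linear strictly hyperbolic system whose source is compactly supported in $x$. So $Y_j$ is smooth and compactly supported in $x$.

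Truncate this series and $\mathcal U$ at the order $\nu$, and denote the truncated $Y$ by $Y^\epsilon$. Define $\Theta$ by $\Theta_x=k(Y^\epsilon)$ everywhere and $\Theta_t=-ck(Y^\epsilon)$ for $x\gg0$. The latter equality then holds everywhere up to $O(\epsilon^{\nu+1})$. Substituting $Y^\epsilon$ and $\varphi=\Theta/\epsilon$ gives $\bar u$. ∎

## 3 The flux estimate

Fix $\bar u$ with $\nu\ge3$ and consider the linearized operator
$$\mathcal Lw=\epsilon w_t+\partial^3w+\partial(f'(\bar u)w).$$
Let $z(x,t)$ solve $z_t+\lambda(Y)z_x=0$, $z(x,0)=x$. Then $z-x$ is bounded, and $z_x$ lies between two positive constants. Put
$$\chi=e^{Kt+Mz},\qquad\|w\|^2=\iint\chi w^2\,dx\,dt .$$

**Theorem 3.1.** *There are positive $K,M,C$ such that, for small $\epsilon$ and all $w\in C_0^\infty(\mathbb R\times I)$,*
$$\|w\|+\|\partial w\|+\|\partial^2w\|\le C\epsilon^{-2}\|\mathcal Lw\|.$$
*The same holds with the weight $1/\chi$.*

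In the proof we assume $1\le K\le M$ and $\epsilon M^2\le1$. Until $K$ and $M$ are chosen, the constants do not depend on them.

We first separate the phase shift from the rest of $w$. In this section
$$\varphi=\Theta/\epsilon,\qquad c=-\Theta_t/\Theta_x,\qquad D=\epsilon(\partial_t+c\partial_x),\qquad q=\partial\bar u,$$
and $f'$ stands for $f'(\bar u)$. Thus $c$ differs from $c(Y)$ by $O(\epsilon)$, and $q$ differs from $U_s$ by $O(\epsilon)$. In particular, $q$ now changes sign. The letters $n,y,y'$ denote the values of these functions at $U(\varphi;Y)$.

We have $D\varphi=0$ and $\partial D=D\partial+\epsilon c_x\partial$. The operator $\partial$ preserves the class of coefficients, and $D$ maps a coefficient to $\epsilon$ times a coefficient. By (1.2), the function
$$\rho=\partial^2q+(f'-c)q$$
is $\epsilon$ times a coefficient. Since $q^2+(\partial q)^2$ is bounded away from zero, we may introduce the coefficients
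$$a=\frac{-\partial q}{q^2+(\partial q)^2},\qquad b=\frac{q}{q^2+(\partial q)^2},\qquad qb-a\,\partial q=1 .$$
Define
$$\psi=bw-a\,\partial w,\qquad H=q\,\partial w-w\,\partial q,\qquad E=\partial^2w+(f'-c)w-\rho\psi,\qquad R=\mathcal Lw-\psi\,\mathcal Lq .$$
Then
$$w=\psi q+aH,\qquad\partial w=\psi\,\partial q+bH.\tag{3.1}$$
Here $\psi$ is the phase shift, while $H$ and $E$ are, to leading order, the variations of the two equations (1.2). For $w=q$ we have $\psi=1$ and $H=E=R=0$. Differentiation gives
$$\partial\psi=\gamma H-aE,\qquad\partial H=qE-a\rho H,\tag{3.2}$$
with the coefficient $\gamma=a\,\partial b+b(b-\partial a)+a^2(f'-c)$.

Next,
$$\mathcal Lw=(D+\epsilon c_x)w+\partial(E+\rho\psi),\qquad \mathcal Lq=(D+\epsilon c_x)q+\partial\rho.$$
Therefore
$$R=qD\psi+D(aH)+\partial E+\rho\,\partial\psi+\epsilon c_xaH.\tag{3.3}$$

Below, $\ell$ denotes any linear combination of $H,E$ with coefficients, and $Q$ denotes any linear combination of
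$$H^2,\quad HE,\quad E^2,\quad H\partial E,\quad HD\psi$$
with coefficients. Put $\mathcal N=\|H\|+\|E\|+\|R\|$.

**Lemma 3.2.** *We have*
$$D\psi=b(R-\partial E)-a\,\partial(R-\partial E)+\epsilon\ell+\epsilon\,\partial\ell,\tag{3.4}$$
*and $\big|\iint\chi Q\big|\le C\mathcal N^2$. Moreover,*
$$ER=DP+\partial J+\epsilon Q,\qquad P=aHE-\tfrac12\gamma H^2,\quad J=\tfrac12E^2+HD\psi.\tag{3.5}$$

*Proof.* By (3.3), $R-\partial E=qD\psi+aDH+\epsilon\ell$. From (3.1) we have $q\,\partial\psi+a\,\partial H+H\partial a=bH$. Apply $\partial$ to the first relation and $D$ to the second. Together they give
$$\partial(R-\partial E)=(\partial q)D\psi+bDH+\epsilon\ell+\epsilon\,\partial\ell.$$
Eliminating $DH$ we obtain (3.4).

Let $A$ be a coefficient. We have $\partial(AH)=\ell$ by (3.2), and $E\,\partial E=\frac12\partial(E^2)$. So integration by parts bounds the integrals of $\chi AH\partial E$, $\chi AH\partial^2E$ and $\chi AH\partial R$ by $C\mathcal N^2$. In view of (3.4) this proves the bound for $Q$.

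Multiply (3.3) by $E$ and use $qE=\partial H+a\rho H$. We obtain
$$ER=\partial J-HD\partial\psi+E\,D(aH)+\epsilon Q .$$
Substitution of $\partial\psi=\gamma H-aE$ gives (3.5). ∎

The pair $(-P,-J)$ consists of the quadratic energy density and its flux. Write $A\approx B$ if $A-B$ is a finite sum of terms $\partial Q$, $DQ$, $\epsilon Q$ and $R\ell$. This relation may be multiplied by coefficients independent of $\varphi$. It implies
$$\Big|\iint\chi(A-B)\Big|\le C\epsilon M\mathcal N^2+C\|R\|\,\mathcal N.\tag{3.6}$$

The next identity is the central point of the paper.

**Lemma 3.3.** *Let $\zeta=H/y$. Then*
$$J+(c-\lambda)P\approx\frac{3ny^2}{2k\mu}\,(\partial\zeta)^2 .$$

*Proof.* Identities between coefficients are needed only to leading order, where they concern a single periodic wave.

By (2.2) the mean of $nq^2$ is $k\mu$. Hence $1-nq^2/(k\mu)=\partial g+O(\epsilon)$ for some coefficient $g$. By (3.5),
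$$(\partial g)J=\partial(gJ)+gDP-gER+\epsilon Q\approx0 .$$
Since $c-\lambda=1/(k\mu)+O(\epsilon)$, we conclude that
$$k\mu\,\big(J+(c-\lambda)P\big)\approx nq^2J+P.$$

In the term $nqH\cdot qD\psi$ substitute $qD\psi$ from (3.3). We have $nqH\,D(aH)\approx0$ and $-nqH\partial E\approx E\,\partial(nqH)$. Thus
$$nq^2J+P\approx\tfrac32nq^2E^2+\big(\partial(nq)+a\big)HE-\tfrac12\gamma H^2 .$$

Consider the leading terms of the coefficients. At a zero of $q$ we have $a=-1/\partial q$, and $n=(\partial q)^{-2}$ by (2.2). So $\beta=(\partial(nq)+a)/q$ is smooth. By (3.2),
$$nq^2J+P\approx\tfrac32n(\partial H)^2-\tfrac12(\partial\beta+\gamma)H^2 .$$
Differentiating $\psi=(w-aH)/q$ we find, to leading order, $\gamma=q^{-2}-\partial(a/q)$. Therefore (2.1) gives
$$\partial\beta+\gamma=q\,(N''+q^{-3})=-\frac{3\,\partial(n\,\partial y)}{y}.$$
This holds on both halves of the period, since $N$ and $q$ change sign together. Finally,
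$$n(\partial H)^2+\frac{\partial(n\,\partial y)}yH^2=ny^2(\partial\zeta)^2+\partial\Big(\frac{n\,\partial y}yH^2\Big).\qquad∎$$

The square in Lemma 3.3 does not control $E$ at the crests and troughs, where $q$ vanishes. We recover it there by local smoothing.

For fixed $t$, let $|\cdot|_j$ be the $L^2(d\varphi)$ norm on the cell $|\varphi-j/2|\le1/4$. The weight varies on a cell by a bounded factor. So $\|g\|^2$ is comparable to $\epsilon\int\sum_j\chi_j|g|_j^2\,dt$, where $\chi_j$ is the value at the center of the cell. Splitting off a neighborhood of the center, we obtain for every $\delta>0$ and small $\epsilon$
$$\int_{\rm cell}|g|\,d\varphi\le\delta|g|_j+C_\delta|qg|_j.\tag{3.7}$$

**Lemma 3.4.** *For small $\epsilon$, $\ \mathcal N\le C(\|\zeta\|+\|\partial\zeta\|+\|R\|)$.*

*Proof.* Let $\psi_j(t)$ be the average of $\psi$ against a fixed smooth bump function of $\varphi-j/2$ supported inside the cell. In the coordinates $(\varphi,t)$ we have $D=\epsilon\partial_t$. So (3.4) and integration by parts give
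$$|\epsilon\dot\psi_j|\le C(|H|_j+|E|_j+|R|_j).$$
By (3.2) and (3.7), the quantity $A_j=|H|_j+|\psi-\psi_j|_j$ satisfies
$$A_j\le\delta|E|_j+C_\delta(|H|_j+|qE|_j).\tag{3.8}$$
Put $w_j=w-\psi_jq$. On the cell the norms of $w_j$, $\partial w_j$ and $\partial^2w_j-E$ are at most $CA_j$, and
$$\mathcal Lw_j=R+(\psi-\psi_j)\mathcal Lq-\epsilon\dot\psi_jq .$$

Choose $\omega\in C_0^\infty(-\frac14,\frac14)$ with $\omega'(0)=1$, and let $\Omega=\chi\,\omega(\varphi-j/2)$. Multiply the last equation by $-\partial(\Omega\,\partial w_j)$ and integrate. The terms $\epsilon\partial_t+\partial^3$ contribute
$$\tfrac32\iint(\partial\Omega)(\partial^2w_j)^2-\tfrac12\iint(\epsilon\Omega_t+\partial^3\Omega)(\partial w_j)^2 .$$
In the term containing $\dot\psi_j$ we move $\partial$ onto $q$. Since $\partial\Omega=\chi(\Theta_x\omega'+O(\epsilon M))$, we arrive at
$$\iint\chi\Theta_x\,\omega'(\varphi-j/2)E^2\le C\epsilon\int\chi_j\Big[(A_j+|R|_j)(A_j+|E|_j)+\epsilon M|E|_j^2\Big]dt .$$

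For a large constant $C_1$, the function $\Theta_x\omega'+C_1q^2$ has a positive lower bound on every cell. Sum over $j$, use (3.8) with a small $\delta$, and recall that $\epsilon M\le\sqrt\epsilon$. We obtain
$$\|E\|\le C(\|H\|+\|qE\|+\|R\|).$$
It remains to use (3.2) and $H=y\zeta$. ∎

The undifferentiated $\zeta$ is controlled by the density $P$.

**Lemma 3.5.** *There is $\kappa>0$ such that, for small $\epsilon$,*
$$\iint\chi P\ge\kappa\|\zeta\|^2-C\|\partial\zeta\|^2-C\|R\|^2 .$$

*Proof.* Put $Z=E-y'\zeta$. Then $qZ=y\,\partial\zeta+O(\epsilon)H$ and
$$P=\big(ayy'-\tfrac12\gamma y^2\big)\zeta^2+ay\,\zeta Z.\tag{3.9}$$

Let us compute the mean of the first coefficient. For a single wave take $w=\partial_hU$, the derivative at fixed $s$. Then $H=1$ and $E=0$, so $w=\psi q+a$ and $\psi_s=\gamma$. Over one period $\psi$ changes by $-\partial_h(1/k)$. Integration by parts gives, for any $g$,
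$$\Lambda(g)=g(u_+)\,\partial_h(1/k)+\int_0^{1/k}g'(U)\,w\,ds=\oint(ag'-\gamma g)\,ds .$$
Hence the mean in question is $\frac12k\Lambda(y^2)$, which is positive by (2.4).

The oscillating part of the coefficient is $\partial g_1+O(\epsilon)$ for some coefficient $g_1$. Its contribution is at most $C\|\zeta\|\,\|\partial\zeta\|+C\epsilon M\|\zeta\|^2$.

For the last term of (3.9) use (3.7) and the bound $\sup_{\rm cell}|\zeta|\le C(|\zeta|_j+|\partial\zeta|_j)$. They give
$$\iint\chi|\zeta Z|\le C(\|\zeta\|+\|\partial\zeta\|)\big(\delta\mathcal N+C_\delta\|\partial\zeta\|+C_\delta\epsilon\|\zeta\|\big).$$
Now apply Lemma 3.4 and choose $\delta$ small. ∎

*Proof of Theorem 3.1.* We have $\chi_x=Mz_x\chi$ and $\chi_t+c\chi_x=K\chi+(c-\lambda)\chi_x$. Integration of (3.5) against $\chi$ gives
$$\iint\chi\Big[KP+Mz_x\big(J+(c-\lambda)P\big)\Big]=-\epsilon^{-1}\iint\chi ER+\iint\chi Q.\tag{3.10}$$
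By Lemmas 3.3 and 3.5 and by (3.6), there is $\kappa_1>0$ such that
$$\kappa K\|\zeta\|^2+(\kappa_1M-CK)\|\partial\zeta\|^2\le C\mathcal N^2+C\epsilon^{-1}\|R\|\,\mathcal N .$$
Use Lemma 3.4, and choose first $K$ and then $M$ large. We obtain $\mathcal N\le C\epsilon^{-1}\|R\|$.

Since $\chi_x/\chi$ is bounded away from zero, integration of $(\chi g^2)_x$ gives
$$\|g\|\le C\epsilon^{-1}\|\partial g\|\tag{3.11}$$
for compactly supported $g$. Thus $\|\psi\|\le C\epsilon^{-1}\mathcal N$ by (3.2). By (3.1) and the definition of $E$,
$$\|w\|+\|\partial w\|+\|\partial^2w\|\le C\epsilon^{-2}\|R\|.$$
Finally, $\mathcal Lq=\partial\mathcal R=O(\epsilon^3)$, so the term $\psi\,\mathcal Lq$ in $R$ is absorbed by the left hand side.

For the weight $1/\chi$ the left hand side of (3.10) changes sign, and nothing else changes. ∎

## 4 Proof of the Realization Theorem

Let $H^j_M$ be the Sobolev space on $\mathbb R$ with the measure $e^{Mx}dx$. This weight is comparable to $\chi$. Put
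$$\mathcal X=\{w\in L^2(I;H^6_M):\ w_t\in L^2(I;H^3_M)\}\subset C(\bar I;H^4_M).$$

**Lemma 4.1.** *For small $\epsilon$ the operator $\mathcal L$ has a right inverse $\mathcal G:L^2(I;H^4_M)\to\mathcal X$ of norm at most $C\epsilon^{-p}$, where $p$ does not depend on $\nu$.*

*Proof.* In this proof $\|\cdot\|$ is the norm with the weight $1/\chi$. The formal adjoint $\mathcal L^*=-(\epsilon\partial_t+\partial^3+f'\partial)$ satisfies $\partial\mathcal L^*=-\mathcal L\partial$.

Let $\mathcal J=1-\epsilon^3\partial$. Its inverse is the convolution with a kernel that decays at the exponential rate $\epsilon^{-4}$. So $\mathcal J^{-1}$ is uniformly bounded in the weighted spaces. From $g\mathcal J=\mathcal Jg+\epsilon^3(\partial g)$ we get
$$\mathcal J^{-7}f'\mathcal J^7-f'=\sum_{j=1}^7\binom7j\epsilon^{3j}\mathcal J^{-j}\,(\partial^jf') .$$
Take $v\in C_0^\infty(\mathbb R\times I)$ and $w=\partial\mathcal J^{-7}v$. It follows that
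$$\|\mathcal Lw+\partial\mathcal J^{-7}\mathcal L^*v\|\le C\epsilon^3(\|w\|+\|\partial w\|).$$

Because of their rapid decay, Theorem 3.1 applies to $w$ and (3.11) applies to $\mathcal J^{-7}v$. We obtain
$$\sum_{j=0}^3\|\partial^j\mathcal J^{-7}v\|\le C\epsilon^{-3}\|\partial\mathcal J^{-7}\mathcal L^*v\|,\qquad\text{whence}\qquad\|\mathcal J^{-4}v\|\le C\epsilon^{-6}\|\mathcal J^{-6}\mathcal L^*v\| .$$

For $r\in L^2(I;H^4_M)$ the functional $\mathcal J^{-6}\mathcal L^*v\mapsto\iint rv$ is therefore bounded. By the Riesz theorem it is given by integration against some $g\in L^2(\chi\,dx\,dt)$, which we take of minimal norm. Then $\mathcal Gr=(\mathcal J^*)^{-6}g$ depends linearly on $r$ and solves $\mathcal L\mathcal Gr=r$. Its time derivative is estimated from this equation. Passing to the ordinary Sobolev norms costs only fixed powers of $\epsilon$. ∎

**Theorem 4.2.** *In the setting (S) let $\nu$ be sufficiently large. For every $L$ and all small $\epsilon$ there is $w\in\mathcal X$ with $\|w\|_{\mathcal X}\le\epsilon$ such that $\bar u+w$ solves (1.1) for $x\ge-L-1$, $t\in I$.*

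*Proof.* Let $\vartheta_0(x)$ be a smooth cutoff, equal to $1$ for $x\ge-L-1$ and to $0$ for $x\le-L-2$. We solve
$$w=-\mathcal G\Big[\vartheta_0\mathcal R+\partial\Big(\vartheta_0\big(f(\bar u+w)-f(\bar u)-f'(\bar u)w\big)\Big)\Big].$$
The weight is bounded below on the support of $\vartheta_0$, and $\vartheta_0\mathcal R$ is compactly supported in $x$.

We use the product estimates in $H^5$ and the embedding $\mathcal X\subset C(\bar I;H^4_M)$. On the ball of radius $\varrho\le1$ in $\mathcal X$ the right hand side has a Lipschitz constant at most $C\epsilon^{-p'}\varrho$. Its norm at $w=0$ is at most $C\epsilon^{\nu-p'}$. The exponent $p'$ does not depend on $\nu$. For $\nu\ge2p'+3$ and $\varrho=\epsilon^{p'+1}$ the contraction principle applies. ∎

*Proof of the Realization Theorem.* Fix $T$ and $L$, and let $\eta>0$ be small. We write $o_\eta$ for a quantity whose upper limit as $\epsilon\to0$ tends to zero as $\eta\to0$.

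*Step 1. Regularization of the edges.* Choose a smooth nondecreasing function $\sigma_0(x)$, equal to $\xi_-+\eta$ for $x\le-\eta$ and to $\xi_+-\eta$ for $x\ge\eta$. The solution of $\sigma_t+\sigma\sigma_x=0$ with this initial value is smooth on the closure of some open interval $I\supset[0,T]$. By Definition 1.3 and Lemma 2.2, the function $Y(\sigma(x,t))$ satisfies (S). Let $\Theta,\bar u,w$ be the corresponding functions from Lemma 2.3 and Theorem 4.2.

For $x\le\xi_-t-\eta$ the wave is $Y(\xi_-+\eta)$, and for $x\ge\xi_+t+\eta$ it is $Y(\xi_+-\eta)$. The first has a small amplitude, and the second is a sparse train of solitons. By Definition 1.3, the mean $\langle(U-u_l)^2+U_s^2\rangle$ of the first and the mean $\langle(U-u_r)^2+U_s^2\rangle$ of the second tend to zero with $\eta$.

On compact subsets of the sector $\sigma\to x/t$ uniformly. All the profiles are uniformly bounded, so thin neighborhoods of the edges and of the vertex contribute little to the $L^2$ norm. Hence
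$$\sup_{0\le t\le T}\|\bar u+w-u^\epsilon_\Theta\|_{L^2(|x|\le L+1)}=o_\eta.\tag{4.1}$$
Now take $T=L=j$. Choose $\eta_j\to0$ and then $\epsilon_j\downarrow0$ so that, for $\epsilon\le\epsilon_j$, the error (4.1) and the $O(\epsilon)$ terms of Lemma 2.3 are less than $1/j$. Using the $j$-th construction for $\epsilon_{j+1}<\epsilon\le\epsilon_j$ proves part ii).

For part i) it suffices, by the same diagonal argument, to construct global solutions for which the supremum in (1.4) is $o_\eta$. Let $V$ be the constant of Lemma A.2, and put
$$L_0=3+T\max|\xi_\pm|,\qquad L=L_0+VT+1.$$
These numbers do not depend on $\eta$. Disturbances in (1.1) propagate to the right with a bounded speed. So we remove the left wave train forward in time, and the right one backward in time.

*Step 2. The left end.* Let $\vartheta$ be a smooth cutoff, equal to $0$ for $x\le-L-1$ and to $1$ for $x\ge-L$. Put
$$u_1=\vartheta(\bar u+w)+(1-\vartheta)u_l.$$
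Its residual is supported in $-L-1\le x\le-L$ and is bounded in $L^2$ as $\epsilon\to0$. Let $u_2$ be the solution of (1.1) with $u_2(\cdot,0)=u_1(\cdot,0)$. It exists on $[0,T]$ by Lemma A.1, with the background $\vartheta\bar u+(1-\vartheta)u_l$.

By Lemma A.2, the difference $d=u_2-u_1$ satisfies
$$\epsilon\sup_{0\le t\le T}\int_{x\ge-L_0}d^2\,dx+\int_0^T\!\!\int_{x\ge-L_0}(\partial d)^2\,dx\,dt\le Ce^{-1/\epsilon}.\tag{4.2}$$

*Step 3. The right end.* Let $u_3$ be the global solution with the value
$$u_3(x,T)=\vartheta(-x)\,u_2(x,T)+(1-\vartheta(-x))\,u_r .$$
It exists by Lemma A.1, with a smooth step as the background. At $t=T$ it coincides with $u_2$ for $x\le L$. Equation (1.1) is invariant under $(x,t)\mapsto(-x,T-t)$. So Lemma A.2 gives (4.2) for $d=u_3-u_2$ in the region $x\le L_0$.

Consequently (4.1) holds for $u_3$ on $|x|\le L_0$. Also, on the strips $L_0-1\le|x|\le L_0$, both $u_2$ and $u_3$ are exponentially close to $\bar u+w$ in the norms of (4.2).

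*Step 4. The tails.* For a constant $u_*$, every solution of (1.1) satisfies
$$\partial_t\tfrac12(u-u_*)^2+\partial_x\Big[\int_{u_*}^u(v-u_*)f'(v)\,dv+\tfrac12\partial^2(u-u_*)^2-\tfrac32(\partial u)^2\Big]=0 .$$
Let $\omega_l$ be a smooth cutoff, equal to $1$ for $x\le-L_0$ and to $0$ for $x\ge-L_0+1$. The variation of $\int\omega_l(u-u_l)^2dx$ on $[0,T]$ is at most
$$C\int_0^T\!\!\int_{-L_0}^{-L_0+1}\big[(u-u_l)^2+(\partial u)^2\big]\,dx\,dt .$$
By Steps 1–3 this is $o_\eta$ for both $u_2$ and $u_3$.

For $u_2$ the integral $\int\omega_l(u-u_l)^2dx$ is $o_\eta$ at $t=0$, hence at $t=T$. There it equals the same integral for $u_3$, which is therefore $o_\eta$ on all of $[0,T]$. The analogous integral on the right is $o_\eta$ for $u_3$ at $t=T$, and so on all of $[0,T]$. Thus the supremum in (1.4) is $o_\eta$ for $u_3$.

Finally, approximate $u_3(\cdot,0)$ in $L^2$ by a smooth function that is constant on each side of a bounded interval. By the last assertion of Lemma A.1, the solution changes by as little as we wish. ∎

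*Proof of Corollary 1.5.* By (1.4) we may replace $u^\epsilon$ by $u^\epsilon_\Theta$. On a compact subset of the sector $\Theta_x$ converges uniformly to a positive continuous function. It remains to average over the successive periods of $\Theta/\epsilon$. ∎

*Proof of Corollary 1.6.* The function $u(x,t)=u^\epsilon(-x,-t)$ solves (1.1), and its data converge to an increasing step. Let $\tilde v$ be the smooth solution of the conservation law whose data are a monotone mollification of this step. With $d=u-\tilde v$ we have
$$\frac12\frac{d}{dt}\int d^2dx=-\int\tilde v_x\big[f(u)-f(\tilde v)-f'(\tilde v)d\big]dx-\epsilon^2\int\tilde v_{xxx}\,d\,dx .$$
The first term on the right is nonpositive. Let $\epsilon\to0$ and then remove the mollification. Thus $u$ converges to the centered rarefaction wave, which is the assertion. ∎

## 5 Weak dispersive shocks

We now prove Theorem 1.4. The degeneration of the characteristic fields at the two edges was studied in greater generality in [2]. We derive what we need directly, including genuine nonlinearity.

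Put $\delta=u_l-u_r$, so that $\delta f''(u_r)>0$. The substitution $u\mapsto u_r+\delta u$, a change of frame and positive rescalings of $x$ and $t$ reduce the problem to the states $1$ and $0$ and the flux
$$\frac{6\,[f(u_r+\delta u)-f(u_r)-\delta f'(u_r)u]}{\delta^2f''(u_r)}=3u^2+O(\delta).$$
This flux, again denoted by $f$, depends smoothly on the parameters $(\delta,u_r)$.

*The KdV case.* For $\delta=0$ write $Y-F=-(u-e_1)(u-e_2)(u-e_3)$, where
$$e_1=r_1+r_2-r_3,\quad e_2=r_1-r_2+r_3,\quad e_3=-r_1+r_2+r_3,\qquad r_1<r_2<r_3 .$$
In these coordinates the Whitham equations are $\partial_tr_i+v_i\,\partial_xr_i=0$ [22]. By Levermore's theorem [17], $v_1<v_2<v_3$ and $\partial v_i/\partial r_i>0$. The vector
$$\partial Y/\partial r_2=(u-e_2)^2+(e_2-e_1)(e_3-e_2)$$
has no real zeros, so it is the principal vector $y$. Letting $r_2$ run from $r_1$ to $r_3$ gives the dispersive shock from $u_l=r_3$ to $u_r=r_1$ found in [14]. Whitham's formulas also give, for $r_1=0$, $r_3=1$ and $r_2\to0$,
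$$v_1=-6+3r_2+O(r_2^2),\qquad v_2=-6+9r_2+O(r_2^2),\qquad v_3\to6,\qquad c\to2.\tag{5.1}$$

On compact parts of these curves, regularity and the inequality $d\lambda(y)>0$ persist for small $\delta$. It remains to study neighborhoods of the two end points, uniformly in $\delta$.

In both cases let $u_0$ be the relevant critical point of $Y-F$, and let $\Delta=|Y-F|(u_0)$. We use the basis $1,\ u-u_0,\ \frac12(u-u_0)^2$ of $\mathcal P$, with the indices $0,1,2$. The nonzero entries of $S$ are $S_{02}=S_{20}=1$ and $S_{11}=-1$. The entries of $W''$ are denoted by $W_{ij}$.

*The harmonic edge.* By the Morse lemma, $W$ and the integrals $\oint g(U)\,ds$ are smooth up to $\Delta=0$, jointly with the parameters. If $g=O((u-u_0)^3)$, the integral is $O(\Delta^{3/2})$, so $\Lambda(g)=0$ at $\Delta=0$. Hence $W_{12}=W_{22}=0$ there, and
$$\det(W''-\mu S)=-(W_{02}-\mu)^2(W_{11}+\mu).$$
By (5.1) the double root and the simple root are distinct and nonzero. For $\Delta>0$ the double root splits into $A\pm\sqrt{\Delta B}$ with smooth $A$ and $B$.

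For KdV, $\sqrt\Delta$ is comparable to $r_2-r_1$, so (5.1) gives $B>0$. This persists for small $\delta$, and the waves near the edge are regular. It also follows that the double root is not semisimple, since otherwise its splitting would be $O(\Delta)$.

Therefore the root $\mu=A+\sqrt{\Delta B}$ and its eigenvector $y$ are smooth in the coordinates $(\alpha,u_0,c)$, $\alpha=\sqrt\Delta$, up to $\alpha=0$. There $y=(u-u_0)^2$. So $d\alpha(y)=y(u_0)/2\alpha$ is smooth, and $y$ is a smooth vector field in these coordinates.

For KdV this field is $\partial/\partial r_2$, and the smooth functions
$$d\alpha(y),\qquad d\lambda(y),\qquad S(y,y)/\alpha$$
are positive at $\alpha=0$. They remain positive for small $\delta$. Thus the principal field is genuinely nonlinear near the edge and transversal to it.

*The soliton edge.* Now $u_0$ is the local minimum of $Y-F$ near $u_-$, and $\kappa^2=c-f'(u_0)>0$. We have
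$$W=A+B\,\Delta\log\Delta,\qquad B|_{\Delta=0}=1/\kappa,\tag{5.2}$$
with new functions $A,B$ of class $C^4$ in $Y$ and the parameters.

Indeed, in a Morse coordinate $v$ the part of $W$ coming from a neighborhood of $u_0$ is
$$2\int_{\sqrt{2\Delta}}^\infty\sqrt{v^2-2\Delta}\;g(v)\,dv,$$
where $g$ is smooth and compactly supported, and $g(0)=1/\kappa$. The substitution $v^2=\tau+2\Delta$ shows that the odd part of $g$ contributes a smooth function, and that a Taylor remainder of high order contributes a $C^4$ function. A term $v^{2j}$ contributes a multiple of $\Delta^{j+1}\log\Delta$ and a smooth function.

We have $d\Delta(p)=-p_0$ and $d^2\Delta(p,r)=p_1r_1/\kappa^2$. With $l=|\log\Delta|$, formula (5.2) gives
$$W_{00}=\frac B\Delta+O(l),\quad W_{01},W_{02}=O(l),\quad W_{11}=-\frac{Bl}{\kappa^2}+O(1),\quad W_{12}=O(1),\quad W_{22}=\omega+o(1).$$
Here $\omega$ is the second derivative of the action of the solitary wave with respect to its speed, at fixed $u_0$. For KdV this action is a positive multiple of $(c-6u_0)^{5/2}$. So $\omega>0$ for small $\delta$, and $\det W''\ne0$ near the edge.

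Substitute $p_0=\Delta^{1/2}\tilde p_0$, $p_1=\Delta^{1/4}\tilde p_1$ and $\mu=\Delta^{-1/2}\tilde\mu$. The pencil $W''-\mu S$ then converges to $\operatorname{diag}(B,0,\omega)-\tilde\mu S$, with the simple eigenvalues $0$ and $\pm\sqrt{B\omega}$. Hence the waves are regular, and the principal family satisfies
$$\mu\sim\sqrt{B\omega/\Delta},\qquad y_0\sim2\sqrt{\omega\Delta/B},\qquad y_1=o(1),\qquad y_2=2 .$$

For any regular wave $d(1/k)(y)=W''(1,y)=\mu\,dc(y)$. Therefore
$$d\lambda(y)=\frac{d\mu(y)}{k\mu^2}=\frac{W'''(y,y,y)}{k\mu^2S(y,y)} .$$
By (5.2), $W'''(y,y,y)=By_0^3\Delta^{-2}+o(\Delta^{-1/2})$, which is positive. So $d\lambda(y)>0$ near the edge.

The field $y$ is bounded, and $d\Delta(y)=-y_0$ is comparable to $-\sqrt\Delta$. So an integral curve starting at a small value $\Delta_0$ reaches $\Delta=0$ after a displacement $O(\sqrt{\Delta_0})$. Along it $\lambda-c=O(l\sqrt\Delta)\to0$. All these estimates are uniform in the parameters.

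*End of the proof.* Take $(r_1,r_3)$ in a small closed disc centered at $(0,1)$, and the corresponding KdV polynomial $Y$ with $r_2=(r_1+r_3)/2$. For small $\delta$ the principal integral curve through $Y$ reaches both edges, and $\lambda$ increases along it. So it is a dispersive shock.

Its end states $(u_r,u_l)$ depend continuously on $(r_1,r_3)$. As $\delta\to0$ this map converges uniformly to the identity. By Brouwer's theorem it takes the value $(0,1)$. ∎

## 6 Examples and concluding remarks

*Example 1.* The flux $f(u)=\sqrt{1+u^2}$ is strictly convex and has a bounded derivative. Every sufficiently small decreasing jump near a given state has a dispersive shock, and this shock is realized by global solutions. By Corollary 1.6, these solutions converge strongly to a continuous solution of the conservation law for $t<0$. For $t>0$ they oscillate in the sector $\xi_-t<x<\xi_+t$, with an amplitude independent of $\epsilon$.

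*Example 2.* Let $f(u)=u^p$ with an integer $p\ge4$. By scaling and Theorem 1.4, there is $\delta_p>0$ such that a dispersive shock exists whenever $0<u_r<u_l<(1+\delta_p)u_r$. Part ii) of the Realization Theorem applies, also for the supercritical powers.

Our construction uses the perturbative series in a different way from [10], whose formal theory was completed in [6]. The series (2.5) is again a perturbation of a hyperbolic system, now the Whitham system. We do not need it to converge or to admit a reducing transformation, because the flux estimate turns a finite truncation into an exact solution.

Several questions remain open.

**Problem 1.** Does (1.4) hold for the pure step data, or for a fixed smooth profile of $x/\epsilon$? This requires a description of the transition layers at the two edges and a stability theory for the Cauchy problem.

**Problem 2.** Extend the Realization Theorem to smooth data with a generic gradient catastrophe. The setting (S) is not restricted to simple waves. So the missing step concerns only the Whitham equations: one has to solve the free boundary problem of [14] and approximate its solution by smooth solutions consisting of positive waves.

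**Problem 3.** Find an analogue of Lemma 3.3 for Hamiltonian perturbations of systems, where short waves can travel in both directions.

## Appendix: The Cauchy problem on a bounded background

Here we assume $|f'|\le B$. Both lemmas follow the methods of [15]. A *background* is a smooth function $b$ on $\mathbb R\times[0,T]$, bounded with all its derivatives, that satisfies (1.1) outside a bounded interval of $x$.

**Lemma A.1.** *For data in $b(\cdot,t_0)+H^j$, with $j\ge4$ and $t_0\in[0,T]$, equation (1.1) has a unique solution in $b+C([0,T];H^j)$. For fixed $\epsilon$ it depends continuously on the data with respect to the $L^2$ norm, uniformly on $[0,T]$.*

*Proof.* Let $\epsilon=1$ and $u=b+v$, and denote the residual of $b$ by $r$. The energy method gives a local solution, which persists as long as the $H^2$ norm of $v$ is bounded.

Put $G=F(b+v)-F(b)-f(b)v$. Then $|G|+|G_b|\le Cv^2$ and $|G_v|\le B|v|$. We have
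$$\frac d{dt}\int\tfrac12v^2=-\int(b_xG_b+rv),\qquad\frac d{dt}\int\big(\tfrac12v_x^2-G\big)=\int(r_{xx}v+rG_v-b_tG_b).$$
These identities bound $v$ in $H^1$, and hence in $L^\infty$.

In the time derivative of $\int(v_{xx}^2-\frac53f'(u)v_x^2)$ the terms $\int f''(u)u_xv_{xx}^2$ cancel. The remaining terms are at most $C(1+\|v_{xx}\|_{L^2}^2)$, because $\|v_x\|_{L^6}^3\le C\|v_x\|^2_{L^2}\|v_{xx}\|_{L^2}$. So the $H^2$ norm stays bounded.

The first identity, with $b$ replaced by another solution and $r=0$, gives uniqueness and continuous dependence. ∎

**Lemma A.2.** *Let each of $u$, $\tilde u$ be the sum of a background and a function in $C([0,T];H^4)$, and let $d=u-\tilde u$ belong to $C([0,T];H^4(x>0))$. Assume that $u$ solves (1.1) and that $\epsilon\tilde u_t+\partial f(\tilde u)+\partial^3\tilde u=r$. Put $V=3+2B+B^2$ and $\Omega=e^{(x-Vt)/\epsilon}$. Then*
$$\epsilon\int\Omega d^2dx\,\Big|_{t}+\int_0^t\!\!\int\Omega\,(\partial d)^2\le\epsilon\int\Omega d^2dx\,\Big|_{0}+\int_0^t\!\!\int\Omega r^2 .$$

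*Proof.* We have $\epsilon d_t+\partial^3d+\partial(\beta d)=-r$, where $|\beta|\le B$ and $\beta_x$ is bounded for fixed $\epsilon$. We may assume that the right hand side of the inequality is finite. Gronwall's inequality for the increasing bounded weights $\Omega/(1+\tau\Omega)$, with $\tau\to0$, shows that the left hand side is finite as well. Then
$$\epsilon\frac d{dt}\int\Omega d^2=\int\Omega\big[(1-V+2\beta)d^2-3(\partial d)^2+2\beta d\,\partial d-2dr\big]\le\int\Omega\big[r^2-(\partial d)^2\big].\qquad∎$$

## References

[1] C. Audiard, L. M. Rodrigues, C. Sun, Linear asymptotic stability of small-amplitude periodic waves of the generalized Korteweg–de Vries equations, arXiv:2306.00376.

[2] S. Benzoni-Gavage, C. Mietka, L. M. Rodrigues, Modulated equations of Hamiltonian PDEs and dispersive shocks, Nonlinearity 34 (2021), 578–641.

[3] S. Benzoni-Gavage, P. Noble, L. M. Rodrigues, Slow modulations of periodic waves in Hamiltonian PDEs, with application to capillary fluids, J. Nonlinear Sci. 24 (2014), 711–768.

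[4] T. Bridges, A. Kostianko, S. Zelik, Validity of the hyperbolic Whitham modulation equations in Sobolev spaces, J. Differential Equations 274 (2021), 971–995.

[5] E. Bukieda, B. de Rijk, Nonlinear stability of periodic waves in the Korteweg–de Vries equation under localized perturbations, arXiv:2607.08401.

[6] G. Carlet, H. Posthuma, S. Shadrin, Deformations of semisimple Poisson pencils of hydrodynamic type are unobstructed, J. Differential Geom. 108 (2018), 63–89.

[7] T. Claeys, T. Grava, Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann–Hilbert approach, Comm. Math. Phys. 286 (2009), 979–1009.

[8] P. Deift, S. Venakides, X. Zhou, New results in small dispersion KdV by an extension of the steepest descent method for Riemann–Hilbert problems, Int. Math. Res. Not. 1997, no. 6.

[9] B. Dubrovin, On Hamiltonian perturbations of hyperbolic systems of conservation laws II: universality of critical behaviour, Comm. Math. Phys. 267 (2006), 117–139.

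[10] B. Dubrovin, S.-Q. Liu, Y. Zhang, On Hamiltonian perturbations of hyperbolic systems of conservation laws I: quasi-triviality of bi-Hamiltonian perturbations, Comm. Pure Appl. Math. 59 (2006), 559–615.

[11] W.-P. Düll, G. Schneider, Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation, J. Nonlinear Sci. 19 (2009), 453–466.

[12] I. Egorova, Z. Gladka, V. Kotlyarov, G. Teschl, Long-time asymptotics for the Korteweg–de Vries equation with steplike initial data, Nonlinearity 26 (2013), 1839–1864.

[13] G. A. El, Resolution of a shock in hyperbolic systems modified by weak dispersion, Chaos 15 (2005), 037103.

[14] A. V. Gurevich, L. P. Pitaevskii, Nonstationary structure of a collisionless shock wave, Sov. Phys. JETP 38 (1974), 291–297.

[15] T. Kato, On the Cauchy problem for the (generalized) Korteweg–de Vries equation, Adv. Math. Suppl. Stud. 8 (1983), 93–128.

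[16] P. D. Lax, C. D. Levermore, The small dispersion limit of the Korteweg–de Vries equation I–III, Comm. Pure Appl. Math. 36 (1983), 253–290, 571–593, 809–830.

[17] C. D. Levermore, The hyperbolic nature of the zero dispersion KdV limit, Comm. Partial Differential Equations 13 (1988), 495–514.

[18] S.-Q. Liu, Y. Zhang, On quasi-triviality and integrability of a class of scalar evolutionary PDEs, J. Geom. Phys. 57 (2006), 101–119.

[19] J. C. Luke, A perturbation method for nonlinear dispersive wave problems, Proc. Roy. Soc. A 292 (1966), 403–412.

[20] Y. Martel, F. Merle, Asymptotic stability of solitons of the gKdV equations with general nonlinearity, Math. Ann. 341 (2008), 391–427.

[21] D. Masoero, A. Raimondo, Semiclassical limit for generalized KdV equations before the gradient catastrophe, Lett. Math. Phys. 103 (2013), 559–583.

[22] G. B. Whitham, Non-linear dispersive waves, Proc. Roy. Soc. A 283 (1965), 238–261.
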